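\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Failure of the Bochner-Riesz conjecture]
{On the failure of the Bochner-Riesz conjecture on compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected compact Lie group of dimension $n$ and rank at least two, with $r$ positive roots. The Bochner-Riesz conjecture predicts that means of every positive order converge in $L^p$ when $|1/p-1/2|\le 1/(2n)$. We prove that on $G$ this is false as soon as
$$\Big|\frac1p-\frac12\Big|>\frac1{2(n+r^2)},$$
a threshold of order $n^{-2}$. For $p<2$ in the same range we obtain functions in $L^p(G)$ whose means of some positive order diverge almost everywhere. Our lower bounds show that the classical sufficient condition $\delta>(n-1)|1/p-1/2|$ is optimal up to an absolute constant whenever $|1/p-1/2|\ge 36/n^2$. Almost everywhere localization fails as well.
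\end{abstract}
\maketitle

\section{Introduction}

The Bochner-Riesz means of a function on the torus $\mathbb T^n$, $n\ge2$, are
$$S_R^\delta(f)(x)=\sum_{|k|<R}\Big(1-\frac{|k|^2}{R^2}\Big)^\delta\widehat f(k)e^{2\pi i\langle k,x\rangle}.$$
Above the critical index $(n-1)/2$ they converge for all $f\in L^1$, in norm and almost everywhere. At that index they may diverge almost everywhere, by a theorem of Stein \cite{Stein1961}. Below it, two conjectures describe what should happen. For $1<p<\infty$ write
$$\theta=\theta(p)=\Big|\frac1p-\frac12\Big|.$$
The Bochner-Riesz conjecture asserts convergence in $L^p$ for
\begin{equation}\label{eq:BR}
\delta>\max\{n\theta-\tfrac12,\,0\}.
\end{equation}
It was proved for $n=2$ by Carleson and Sj\"olin \cite{CS}, and a proof for $n=3$ has been announced in \cite{OAI}. Tao's conjecture \cite{Tao} asserts almost everywhere convergence for $f\in L^p$, $p<2$, when $\delta>\max\{(n-\frac12)\theta-\frac14,\,0\}$. Thus every positive order should suffice for norm convergence if $\theta\le 1/(2n)$, and for almost everywhere convergence if $\theta\le 1/(2(2n-1))$.

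Now let $G$ be a connected, simply connected, compact semisimple Lie group of dimension $n$ and rank $m$. It has $r=(n-m)/2$ positive roots. With the notation of Section \ref{sec:prelim}, its Bochner-Riesz means are
$$S_R^\delta(f)=\sum_{\lambda\in\Lambda,\ |\lambda+\rho|<R}\Big(1-\frac{|\lambda+\rho|^2}{R^2}\Big)^\delta d_\lambda\chi_\lambda*f .$$
Clerc \cite{Clerc} proved convergence on $L^1(G)$ for $\delta>(n-1)/2$. By interpolation, $\delta>(n-1)\theta$ suffices on $L^p(G)$, both in norm and almost everywhere. Chen and Fan \cite{ChenFan} extended Stein's divergence theorem to $G$. So on $L^1$ the critical index of $G$ is that of the torus. Let
$$\delta_G(p)=\inf\Big\{\delta\ge0:\ \sup_{R>0}\|S_R^\delta\|_{L^p(G)\to L^p(G)}<\infty\Big\}.$$
For large $\theta$ this number is also the Euclidean one. That was shown on all compact manifolds by Sogge \cite{Sogge1987} for $\theta\ge1/(n+1)$, and by Guth, Hickman and Iliopoulou \cite{GHI} for $\theta\ge 2/(3n+1)$.

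We show that for smaller $\theta$ the group and the torus behave very differently. Put
\begin{equation}\label{eq:beta}
\beta(p)=\max_{0\le j\le r}\frac{N_j\theta-\frac12}{8j+4},\qquad N_j=(2j+1)r-j(j-1)+m .
\end{equation}
Since $N_r=n+r^2$, we have
\begin{equation}\label{eq:window}
\beta(p)>0\qquad\text{whenever}\qquad\theta>\frac1{2(n+r^2)}.
\end{equation}

\begin{theorem}\label{thm:norm}
Suppose $m\ge2$ and $1<p<\infty$. Then $\delta_G(p)\ge\beta(p)$.
\end{theorem}

\begin{theorem}\label{thm:ae}
Suppose $m\ge2$, $1<p<2$ and $0\le\delta<\beta(p)$. Then there is an $f\in L^p(G)$ with
$$\limsup_{R\to\infty}|S_R^\delta(f)(x)|=\infty,\quad\text{a.e. }x\in G.$$
\end{theorem}

By \eqref{eq:window}, the conjecture \eqref{eq:BR} is false on every $G$ other than $SU(2)$. Tao's conjecture is false when $r^2\ge n$, that is, on every $G$ other than $SU(2)$ and $SU(2)\times SU(2)$. On $E_8$, for example, \eqref{eq:BR} predicts that all positive orders suffice for $2\le p\le 2+2/247$, whereas they do not once $p>2+2/14647$.

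The lower bound also gives the order of magnitude of $\delta_G(p)$, uniformly in $G$, outside a window of width $O(n^{-2})$.

\begin{corollary}\label{cor:order}
Suppose $m\ge2$. Then $\delta_G(p)\ge\frac14(r\theta-\sqrt\theta)$. In particular,
$$\frac{n\theta}{24}\le\delta_G(p)\le(n-1)\theta\qquad\text{if }\ \theta\ge\frac{36}{n^2}.$$
For $p<2$ the same bounds hold for the infimum of the orders that give almost everywhere convergence on $L^p(G)$.
\end{corollary}

For simple groups $r\sim n/2$ as $n\to\infty$. Interpolating the result of \cite{GHI} with $L^2$, we then find
$$\Big(\frac18-o(1)\Big)n\theta\le\delta_G(p)\le\frac14n\theta\qquad\text{if }\ n^2\theta\to\infty,\quad \theta\le\frac2{3n+2}.$$
We do not determine $\delta_G(p)$ exactly, and our method gives nothing for $SU(2)$.

The obstruction is a compression of curved tubes. This phenomenon was discovered by Bourgain \cite{Bourgain} and studied further by Wisewell \cite{Wisewell}. Minicozzi and Sogge \cite{MS} realized it with the geodesics of specially built metrics; see also \cite{Sogge1999}. The closest earlier results are those of Guo, Wang and Zhang \cite{GWZ} and of Dai, Gong, Guo and Zhang \cite{DGGZ}. Together they show that, when the curvature is not constant, oscillatory integrals with the distance function as phase do not satisfy the Euclidean estimates near $p=2n/(n-1)$. Some failure on $G$ near that exponent was therefore to be expected. Bochner-Riesz means on general closed manifolds are also studied in the recent preprints \cite{PreA,PreB}. To our knowledge, the threshold of order $n^{-2}$ on $G$, Corollary \ref{cor:order}, and the resulting divergence theorems are new.

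The passage from compression to unboundedness follows Fefferman \cite{Fefferman} and \cite{MS}. The new ingredient is a family of geodesics with a very strong compression. Along a geodesic of $G$ the Jacobi equation has constant coefficients, so all derivatives of a Jacobi field are again Jacobi fields. We build the family from successive derivatives, and its Jacobian is then a product of Wronskians. A Wronskian of $q$ odd functions vanishes at the origin to order at least $q(q+1)/2$, a fact familiar from the Korteweg-de Vries equation (cf. \cite{AM}). This produces a zero of order at least $n+r^2-1$. For straight lines the order is at most $n-1$.

Section \ref{sec:prelim} fixes notation and relates $S_R^\delta$ to an oscillatory integral operator. In Section \ref{sec:main} we derive the results above from a statement about Jacobi fields, Lemma \ref{lem:jacobi}, which is proved in Section \ref{sec:jacobi}. Section \ref{sec:loc} deals with localization.

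We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $R$ and of the points and functions involved, and $X\approx Y$ if $X\lesssim Y\lesssim X$.

\section{Notation and Preliminaries}\label{sec:prelim}

Give the Lie algebra $\mathfrak g$ the inner product equal to minus the Killing form. Let $d$ be the resulting bi-invariant distance, $B(x,t)$ its balls, and $e$ the identity. Haar measure has total mass one.

Let $\mathfrak t$ be the Lie algebra of a maximal torus and $\Gamma=\{\gamma\in\mathfrak t:\exp\gamma=e\}$. Let $A\subset\mathfrak t$ be a system of positive roots, $\rho$ half their sum, and $\Lambda$ the set of dominant weights. The representation with highest weight $\lambda$ has dimension $d_\lambda$ and character $\chi_\lambda$. We have an orthogonal decomposition
$$\mathfrak g=\mathfrak t\oplus\bigoplus_{\alpha\in A}\mathfrak g_\alpha,\qquad\dim\mathfrak g_\alpha=2,$$
and for $\xi\in\mathfrak t$ the operator $(\operatorname{ad}\xi)^2$ acts on $\mathfrak g_\alpha$ as $-\langle\alpha,\xi\rangle^2$.

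For an even Schwartz function $\varphi$ on $\mathbb R$, put
$$K^\varphi=\sum_{\lambda\in\Lambda}\varphi(|\lambda+\rho|)\,d_\lambda\chi_\lambda .$$
Let $\Phi$ be the radial profile of the Fourier transform of $\varphi(|\cdot|)$ on $\mathbb R^n$:
\begin{equation}\label{eq:hankel}
\Phi(\tau)=(2\pi)^{n/2}\int_0^\infty\varphi(s)\frac{J_{n/2-1}(\tau s)}{(\tau s)^{n/2-1}}\,s^{n-1}\,ds .
\end{equation}
We use Clerc's form of the Poisson summation formula.

\begin{lemma}[{\cite[Theorem 1]{Clerc}; see also \cite[Section 2]{ChenFan}}]\label{lem:poisson}
There is a constant $c_G\ne0$ such that, for regular $\xi\in\mathfrak t$,
$$K^\varphi(\exp\xi)=\frac{c_G}{\prod_{\alpha\in A}\sin\frac{\langle\alpha,\xi\rangle}2}\sum_{\gamma\in\Gamma}\Big(\prod_{\alpha\in A}\langle\alpha,\xi+\gamma\rangle\Big)\Phi(|\xi+\gamma|).$$
\end{lemma}

The formula is stated in \cite{ChenFan} for compactly supported $\varphi$. It extends to our $\varphi$ because both sides are continuous in the Schwartz topology.

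Fix $\varepsilon_0>0$ smaller than the injectivity radius of $G$, such that $2\varepsilon_0<|\gamma|$ for $\gamma\in\Gamma\setminus\{0\}$ and $\varepsilon_0|\alpha|\le\pi$ for $\alpha\in A$. Let $0<t_0<\varepsilon_0/4$; this number will be chosen in Section \ref{sec:main}. Take $\psi\in C_c^\infty(0,\varepsilon_0)$ equal to $1$ on $[t_0/2,2t_0]$, and set
$$\phi(s)=\int\psi(t)e^{-ist}\,dt,\qquad\varphi_R(s)=\phi(s-R)+\phi(-s-R),\qquad T_Rf=K^{\varphi_R}*f .$$

\begin{lemma}\label{lem:kernel}
There are a constant $c\ne0$ and a positive function $a\approx1$, both independent of $R$, such that for $t_0/2\le d(x,y)\le2t_0$ and $R\ge1$,
$$K^{\varphi_R}(xy^{-1})=R^{\frac{n-1}2}\Big(c\,a(x,y)e^{iRd(x,y)}+O(R^{-1})\Big).$$
\end{lemma}

\begin{proof}
Let $\Phi_R$ be given by \eqref{eq:hankel} with $\varphi=\varphi_R$. We have
$$\varphi_R(s)=2\int\psi(t)e^{iRt}\cos(st)\,dt.$$
By finite speed of propagation for the wave equation on $\mathbb R^n$, $\Phi_R(\tau)=0$ for $\tau\ge\varepsilon_0$.

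The element $xy^{-1}$ is conjugate to $\exp\xi$ for some $\xi\in\mathfrak t$ with $|\xi|=d(x,y)$. Only $\gamma=0$ contributes in Lemma \ref{lem:poisson}, so
$$K^{\varphi_R}(xy^{-1})=c_G\,\Phi_R(d(x,y))\prod_{\alpha\in A}\frac{\langle\alpha,\xi\rangle}{\sin\frac{\langle\alpha,\xi\rangle}2}.$$
By continuity this also holds for singular $\xi$. Each factor in the product lies in $[2,\pi]$.

Let $\tau\in[t_0/2,2t_0]$. Up to a rapidly decreasing error, we may replace $\varphi_R(s)$ in \eqref{eq:hankel} by $\phi(s-R)$ and restrict to $|s-R|\le R/2$. There we use
$$J_{n/2-1}(z)=z^{-1/2}(c_+e^{iz}+c_-e^{-iz})+O(z^{-3/2}),\qquad c_\pm\neq0.$$
Since $\int\phi(s)e^{\pm i\tau s}ds=2\pi\psi(\pm\tau)$, we get
$$\Phi_R(\tau)=(2\pi)^{\frac n2+1}\Big(\frac R\tau\Big)^{\frac{n-1}2}\big(c_+\psi(\tau)e^{iR\tau}+c_-\psi(-\tau)e^{-iR\tau}\big)+O\big(R^{\frac{n-3}2}\big).$$
Finally, $\psi(\tau)=1$ and $\psi(-\tau)=0$.
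\end{proof}

The next lemma is a standard subordination argument, which we need in a localized form.

\begin{lemma}\label{lem:sub}
Let $E,F\subset G$ be measurable, $1<p<\infty$ and $\delta\ge0$. If the operators $\one_ES_R^\delta\one_F$, $R>0$, are uniformly bounded on $L^p(G)$, then
$$\|\one_ET_R\one_F\|_{L^p\to L^p}\lesssim R^\delta,\qquad R\ge1.$$
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(1/4,4)$ equal to $1$ on $[1/2,2]$. The multiplier $\varphi_R(s)(1-\eta(s^2/R^2))$ decreases rapidly in $s$, uniformly in $R$. Its kernel is therefore uniformly bounded, and it contributes $O(1)$.

Write the remaining multiplier as
$$\varphi_R(s)\eta(s^2/R^2)=g\Big(\frac{s^2-R^2}R\Big).$$
The function $g$ is supported in $(-R,3R)$ and stays in a bounded subset of the Schwartz class as $R$ varies. Fix an integer $k\ge\delta+2$. Taylor's formula and the beta integral give
$$g(x)=\int_{\mathbb R}(w-x)_+^\delta\,g_\delta(w)\,dw,$$
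where
$$g_\delta(w)=\frac{(-1)^k}{\Gamma(\delta+1)\Gamma(k-\delta-1)}\int_w^\infty(y-w)^{k-\delta-2}g^{(k)}(y)\,dy .$$
Clearly $g_\delta(w)=0$ for $w\ge3R$. Also $|g_\delta(w)|\lesssim(1+|w|)^{-\delta-2}$. For $w\ge-1$ this follows from the decay of $g^{(k)}$. For $w<-1$, cut off smoothly to $|y|\le|w|/2$ and integrate by parts $k$ times.

The operator with the remaining multiplier thus equals
$$\int_{-R}^{3R}g_\delta(w)(R+w)^\delta\,S^\delta_{\sqrt{R^2+Rw}}\ dw,$$
and the lemma follows from Minkowski's inequality.
\end{proof}

We also recall the Jacobi equation on $G$. Let $v\in\mathfrak t$ be a unit vector and $\sigma(t)=\exp(tv)$. Extend an orthonormal basis of $v^\perp\subset\mathfrak g$ to a parallel frame $e_1(t),\dots,e_{n-1}(t)$ along $\sigma$. The curvature tensor of $G$ is parallel. So in this frame the normal Jacobi fields are the solutions of the constant coefficient system
\begin{equation}\label{eq:jacobi}
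y''+\mathcal K_vy=0,\qquad\mathcal K_v=-\tfrac14(\operatorname{ad}v)^2\big|_{v^\perp}.
\end{equation}
The operator $\mathcal K_v$ vanishes on $\mathfrak t\cap v^\perp$ and equals $\langle\alpha,v\rangle^2/4$ on $\mathfrak g_\alpha$.

\section{Proof of Theorems \ref{thm:norm} and \ref{thm:ae}}\label{sec:main}

From now on $m\ge2$. The geometric input is the following lemma, which is proved in Section \ref{sec:jacobi}.

\begin{lemma}\label{lem:jacobi}
There are a unit vector $v\in\mathfrak t$, a real $(n-1)\times(n-1)$ matrix solution $Y(t)$ of \eqref{eq:jacobi}, and a triangular matrix $U(t)$ with polynomial entries and unit diagonal, with these properties.

(i) $\det Y(t)$ is not identically zero.

(ii) For $|t|\le1$, the $i$-th column of $Y(t)U(t)$ is $O(|t|^{\nu_i})$. Up to order, the list $\nu_1,\dots,\nu_{n-1}$ consists of the odd numbers $1,3,\dots,2r+1$, of $m-2$ further ones, and of $r$ zeros.
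\end{lemma}

For $0\le j\le r$ these exponents satisfy
\begin{equation}\label{eq:count}
\sum_i\min\{\nu_i,2j+1\}=j^2+(r+1-j)(2j+1)+m-2=N_j-1 .
\end{equation}

The function $\det Y$ is analytic. We can therefore choose $t_0\in(0,\varepsilon_0/4)$ and $c_0\in(0,t_0/16)$ so that $Y(t)$ is invertible on $[t_0-c_0,t_0+2c_0]$. Put
$$B_0=B(e,t_0/8),\qquad B_1=B(\sigma(t_0),t_0/8).$$
Lemma \ref{lem:kernel} applies to all $x\in B_0$ and $y\in B_1$.

Near $\sigma([-2t_0,2t_0])$ we use Fermi coordinates: $(t,z)\in\mathbb R\times\mathbb R^{n-1}$ stands for the point $\operatorname{Exp}_{\sigma(t)}(\sum z_ie_i(t))$, where $\operatorname{Exp}$ is the Riemannian exponential map. For small $u\in\mathbb R^{n-1}$, let $\sigma_u$ be the unit speed geodesic that starts at $(0,Y(0)u)$ in the direction $(1,Y'(0)u)$. Along $\sigma$ the metric is Euclidean to first order in these coordinates. Hence the variation fields of this family at $u=0$ are the columns of $Y$, and Taylor's formula gives
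\begin{equation}\label{eq:linear}
\sigma_u(t)=(t,Y(t)u)+O(|u|^2),\qquad|t|\le\tfrac32t_0 .
\end{equation}

Fix $0\le j\le r$ and let $R$ be large. Set
$$s=2j+1,\qquad\ell=R^{-\frac1{4s}},\qquad M=R^{\frac{N_j-1}{4s}},\qquad V=R^{-\frac{n-1}4},\qquad h=\epsilon R^{-1/2},$$
where the small constant $\epsilon>0$ is chosen below. Let
$$\mathcal U=\{u\in R^{-1/2}\mathbb Z^{n-1}:\ |u|\le R^{-1/4}\}.$$
For $u\in\mathcal U$, let $P_u$ be the $h$-neighborhood of $\sigma_u([t_0,t_0+c_0])$, and let $Q_u$ be the $h$-neighborhood of $\sigma_u([0,\ell])$. Then $P_u\subset B_1$ and $Q_u\subset B_0$. Since $\#\mathcal U\approx R^{(n-1)/4}$ and $\ell\ge h$,
\begin{equation}\label{eq:mass}
\sum_{u\in\mathcal U}|P_u|\approx V,\qquad\sum_{u\in\mathcal U}|Q_u|\approx\ell V .
\end{equation}

The tubes $P_u$ are essentially disjoint, while their continuations $Q_u$ overlap heavily.

\begin{lemma}\label{lem:tubes}
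If $\epsilon$ is small enough, then for all large $R$:

(i) $\sum_{u\in\mathcal U}\one_{P_u}\lesssim1$;

(ii) $\big|\bigcup_{u\in\mathcal U}Q_u\big|\lesssim\ell V/M$;

(iii) for each $u\in\mathcal U$ there is an $f_u$ with $|f_u|=\one_{P_u}$ and $|T_Rf_u|\gtrsim1$ on $Q_u$.
\end{lemma}

\begin{proof}
For $u\in\mathcal U$ the error in \eqref{eq:linear} is $O(R^{-1/2})$. So every point $(t,z)$ of $P_u\cup Q_u$ satisfies
\begin{equation}\label{eq:slice}
|z-Y(t)u|\lesssim R^{-1/2}.
\end{equation}

(i) On $P_u$ we have $t\in[t_0-c_0,t_0+2c_0]$, where $Y(t)^{-1}$ is bounded. By \eqref{eq:slice}, the point $(t,z)$ determines $u$ up to $O(R^{-1/2})$. This leaves $O(1)$ elements of $\mathcal U$.

(ii) On $Q_u$ we have $|t|\le2\ell$. Fix such a $t$ and write
$$Y(t)u=Y(t)U(t)w,\qquad w=U(t)^{-1}u,\qquad |w|\lesssim R^{-1/4}.$$
By Lemma \ref{lem:jacobi}(ii), all the points $Y(t)u$ lie in a Minkowski sum of $n-1$ segments of lengths $O(R^{-1/4}\ell^{\nu_i})$. The number of balls of radius $R^{-1/2}$ needed to cover this sum is at most a constant times
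$$\prod_i\max\{1,R^{1/4}\ell^{\nu_i}\}=\prod_iR^{\frac{s-\min\{\nu_i,s\}}{4s}}=\frac{R^{(n-1)/4}}M .$$
The last equality is \eqref{eq:count}. By \eqref{eq:slice}, the slice of $\bigcup Q_u$ at time $t$ has measure $O(V/M)$. Now integrate in $t$.

(iii) Put $x_u=\sigma_u(0)$ and $y_u=\sigma_u(t_0)$, and consider
$$\Psi(x,y)=d(x,y)-d(x,y_u)-d(x_u,y)+t_0,\qquad x\in B_0,\ y\in B_1 .$$
This function is smooth, and its second derivatives are bounded uniformly in $u$.

Let $x=\sigma_u(t)$ and $y=\sigma_u(t')$ with $0\le t\le\ell$ and $t_0\le t'\le t_0+c_0$. Then $\Psi(x,y)=0$, because $\sigma_u$ is minimizing. The gradient of $\Psi$ also vanishes there. Indeed, $d(\cdot,y)$ and $d(\cdot,y_u)$ both have gradient $-\sigma_u'(t)$ at $x$, and $d(x,\cdot)$ and $d(x_u,\cdot)$ both have gradient $\sigma_u'(t')$ at $y$.

It follows that $|\Psi|\le Ch^2$ on $Q_u\times P_u$, with $C$ independent of $\epsilon$. Choose $\epsilon$ so that $C\epsilon^2\le1$, and define
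$$f_u(y)=\one_{P_u}(y)e^{-iRd(x_u,y)}.$$
For $x\in Q_u$, Lemma \ref{lem:kernel} gives
$$|T_Rf_u(x)|\ge R^{\frac{n-1}2}\Big(|c|\,\Big|\int_{P_u}a(x,y)e^{iR\Psi(x,y)}dy\Big|-O\big(R^{-1}|P_u|\big)\Big).$$
Since $a\approx1$ is positive and $\cos(R\Psi)\ge\cos1$, the right side is $\gtrsim R^{(n-1)/2}|P_u|\gtrsim1$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $2<p<\infty$ and $0\le\delta<\beta(p)$. Then
$$\sup_{R>0}\|\one_{B_0}S_R^\delta\one_{B_1}\|_{L^p\to L^p}=\sup_{R>0}\|\one_{B_1}S_R^\delta\one_{B_0}\|_{L^{p'}\to L^{p'}}=\infty .$$
\end{lemma}

\begin{proof}
The two norms agree because $S_R^\delta$ is self-adjoint. Choose $j$ attaining the maximum in \eqref{eq:beta}, and let $C_R$ be the norm of $\one_{B_0}T_R\one_{B_1}$ on $L^p$. By the Marcinkiewicz-Zygmund inequality, Lemma \ref{lem:tubes}(i) and \eqref{eq:mass},
$$\Big\|\Big(\sum_u|T_Rf_u|^2\Big)^{1/2}\Big\|_{L^p(B_0)}\lesssim C_R\Big\|\Big(\sum_u\one_{P_u}\Big)^{1/2}\Big\|_{L^p}\lesssim C_RV^{1/p}.$$
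Let $Q=\bigcup Q_u$. Using \eqref{eq:mass}, Lemma \ref{lem:tubes}(iii), H\"older's inequality and Lemma \ref{lem:tubes}(ii), we obtain
$$\ell V\lesssim\int_Q\sum_u|T_Rf_u|^2\lesssim|Q|^{1-\frac2p}\,C_R^2V^{\frac2p}\lesssim\Big(\frac{\ell V}M\Big)^{1-\frac2p}C_R^2V^{\frac2p}.$$
Since $1/p=1/2-\theta$, this says that
$$C_R\gtrsim\ell^{1/p}M^\theta=R^{\frac{N_j\theta-1/2}{4s}}=R^{\beta(p)}.$$
If the supremum in the statement were finite, Lemma \ref{lem:sub} would give $C_R\lesssim R^\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
For $p=2$ we have $\beta(p)<0$ and there is nothing to prove. For $p\ne2$ apply Lemma \ref{lem:local}, noting that $\beta(p)=\beta(p')$.
\end{proof}

For Theorem \ref{thm:ae} we use Stein's maximal principle \cite{Stein1961b}. Let $1\le p\le2$, and let $(L_k)$ be bounded operators on $L^p(G)$ that commute with left translations. Suppose that for each $f\in L^p(G)$ we have $\limsup_k|L_kf|<\infty$ on some set of positive measure. Then $\sup_k|L_kf|$ is of weak type $(p,p)$.

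\begin{proof}[Proof of Theorem \ref{thm:ae}]
Since $\beta$ is continuous, there is a $q\in(p,2)$ with $\delta<\beta(q)$. By Lemma \ref{lem:local}, there are radii $R_k$ with
\begin{equation}\label{eq:radii}
\|\one_{B_1}S_{R_k}^\delta\one_{B_0}\|_{L^q\to L^q}\to\infty .
\end{equation}
Necessarily $R_k\to\infty$, since the kernels of $S_R^\delta$ are uniformly bounded for bounded $R$.

Suppose the theorem fails. By Stein's principle, the operators $S_{R_k}^\delta$ are then uniformly of weak type $(p,p)$. They are contractions on $L^2$, so by the Marcinkiewicz interpolation theorem they are uniformly bounded on $L^q$. This contradicts \eqref{eq:radii}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
The upper bound was recalled in the introduction. For the lower bound we may assume $r\theta>\sqrt\theta$. Then $j=\lfloor\theta^{-1/2}\rfloor\le r$. We have $N_j/(2j+1)\ge r-j/2$ and $16j+8\ge8\theta^{-1/2}$, so
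$$\beta(p)\ge\frac\theta4\Big(r-\frac j2\Big)-\frac1{16j+8}\ge\frac{r\theta-\sqrt\theta}4 .$$
There are $m$ simple roots, so $r\ge m$ and hence $r\ge n/3$. If $\theta\ge36/n^2$, then $\sqrt\theta\le r\theta/2$, and $\beta(p)\ge r\theta/8\ge n\theta/24$. It remains to apply Theorems \ref{thm:norm} and \ref{thm:ae}.
\end{proof}

\section{Proof of Lemma \ref{lem:jacobi}}\label{sec:jacobi}

We first treat a system whose frequencies are distinct. We interpret $\sin(kt)/k$ as $t$ when $k=0$.

\begin{lemma}\label{lem:wronskian}
Let $k_1,\dots,k_q\ge0$ be distinct. Define the column vector and the $q\times q$ matrix
$$J(t)=\Big(\frac{\sin k_it}{k_i}\Big)_{1\le i\le q},\qquad W(t)=\big[J(t),J'(t),\dots,J^{(q-1)}(t)\big],$$
and number the columns from $0$ to $q-1$. Then
$$W''+\operatorname{diag}(k_i^2)\,W=0,$$
and $\det W$ is not identically zero. Moreover, there is a lower triangular polynomial matrix $U(t)$ with unit diagonal such that, for $0\le2b\le q-1$ and $|t|\le1$, column $2b$ of $W(t)U(t)$ is $O(|t|^{2q-1-4b})$.
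\end{lemma}

\begin{proof}
The vector $J$ solves the differential equation, and so do its derivatives, since the coefficients are constant. The components of $J$ are linearly independent analytic functions. Hence their Wronskian $\det W$ is not identically zero.

For $l\ge0$ consider the operator
$$D_l=\prod_{i=1}^l\Big(1-\frac1{2i-1}\,t\frac d{dt}\Big)=1+\sum_{i=1}^lc_{l,i}\,t^i\frac{d^i}{dt^i},$$
where the $c_{l,i}$ are real constants. It maps each monomial to a multiple of itself, and it annihilates $t,t^3,\dots,t^{2l-1}$. Therefore $D_lF=O(|t|^{2l+1})$ for every odd entire function $F$.

Apply this to the odd function $J^{(2b)}$, with $l=q-1-2b$. We get
$$J^{(2b)}(t)+\sum_{i=1}^{l}c_{l,i}\,t^iJ^{(2b+i)}(t)=O(|t|^{2q-1-4b}).$$
The left side is column $2b$ of $W$ plus a combination of later columns with polynomial coefficients. These coefficients define the even-numbered columns of $U$. For its odd-numbered columns we take those of the identity matrix.
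\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:jacobi}]
No two positive roots are equal or opposite. So we can choose a unit vector $v\in\mathfrak t$, outside a finite union of hyperplanes, for which the $r$ numbers
$$k_\alpha=\tfrac12|\langle\alpha,v\rangle|,\qquad\alpha\in A,$$
are nonzero and distinct. The operator $\mathcal K_v$ has each eigenvalue $k_\alpha^2$ with multiplicity two. It has the eigenvalue $0$ with multiplicity $m-1\ge1$.

Split an orthonormal basis of eigenvectors into the following blocks:
\begin{itemize}
\item a block of size $r+1$, containing one vector from each $\mathfrak g_\alpha$ and one from $\mathfrak t\cap v^\perp$;
\item a block of size $r$, containing the other vector from each $\mathfrak g_\alpha$;
\item $m-2$ blocks of size one, containing the remaining vectors from $\mathfrak t\cap v^\perp$.
\end{itemize}
Within each block the eigenvalues are distinct. Let $Y$ and $U$ be the block diagonal matrices whose blocks are given by Lemma \ref{lem:wronskian}. Then $Y$ solves \eqref{eq:jacobi}. Its determinant is a product of analytic functions, none of which is identically zero. This proves (i).

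The first block supplies the exponents $2r+1,2r-3,2r-7,\dots$, and the second supplies $2r-1,2r-5,\dots$. Each list continues as long as its terms are positive, so together they contain every odd number from $1$ to $2r+1$ exactly once. Each block of size one supplies the exponent $1$. The other
$$(n-1)-(r+1)-(m-2)=r$$
columns are bounded. This proves (ii).
\end{proof}

\section{Remarks on localization}\label{sec:loc}

Chen and Fan \cite{ChenFan} showed that almost everywhere localization holds on $L^1(G)$ at the critical index. In Lemma \ref{lem:local} the input and the output live on disjoint balls. As a result, this property fails in the whole range of Theorem \ref{thm:ae}.

\begin{proposition}
Suppose $m\ge2$, $1<p<2$ and $0\le\delta<\beta(p)$. Then there is an $f\in L^p(G)$ that vanishes on a ball $B$ and satisfies
$$\limsup_{R\to\infty}|S_R^\delta(f)(x)|=\infty$$
on a subset of $B$ of positive measure.
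\end{proposition}

\begin{proof}
Take $q$ and $R_k$ as in \eqref{eq:radii}, and put $S^*f=\sup_k|S_{R_k}^\delta(f)|$. Let $2B_0$ and $2B_1$ be the concentric balls of twice the radius. They are disjoint.

Suppose that $S^*f<\infty$ a.e. on $2B_1$ for every $f\in L^p(2B_0)$. By Banach's principle, $S^*$ is continuous from $L^p(2B_0)$ into the measurable functions on $2B_1$ with convergence in measure. Nikishin's theorem \cite{Nikishin} states that, for $1\le p\le2$, such a sublinear operator is of weak type $(p,p)$ after a set of arbitrarily small measure is removed. So there is an $E\subset2B_1$ with $|2B_1\setminus E|<|B_0|/2$ and
$$|\{x\in E:S^*f(x)>\tau\}|\lesssim\tau^{-p}\|f\|_p^p,\qquad f\in L^p(2B_0),\ \tau>0 .$$

Let $f\in L^p(B_0)$ and $g\in B_0$. The translate $f_g=f(g^{-1}\,\cdot\,)$ belongs to $L^p(2B_0)$, and $S^*f_g(gx)=S^*f(x)$. For each $x\in B_1$ we have $B_0x\subset2B_1$, so $gx\in E$ for at least half of the $g\in B_0$. By Fubini's theorem,
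$$|\{x\in B_1:S^*f(x)>\tau\}|\le\frac2{|B_0|}\int_{B_0}|\{x\in E:S^*f_g(x)>\tau\}|\,dg\lesssim\tau^{-p}\|f\|_p^p .$$
Thus the operators $\one_{B_1}S_{R_k}^\delta\one_{B_0}$ are uniformly of weak type $(p,p)$. Interpolation with $L^2$ contradicts \eqref{eq:radii}.

Hence $S^*f=\infty$ on a subset of $B=2B_1$ of positive measure, for some $f\in L^p(2B_0)$. Each $S^\delta_{R_k}(f)$ is bounded and $R_k\to\infty$, so the proposition follows.
\end{proof}

We close with two questions that remain open. The first is whether there is any $p\ne2$ with $\delta_G(p)=0$ when $m\ge2$. By Theorem \ref{thm:norm}, such a $p$ must satisfy $\theta\le1/(2(n+r^2))$. The second is to find the correct constant, between $1/8$ and $1/4$, in the estimate for large simple groups. Our loss of a factor of two comes from the quadratic error in \eqref{eq:linear}, which confines the family to $|u|\le R^{-1/4}$.

\end{document}
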